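\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}

\title{Rational approximation to logarithmic numbers\\[4pt]
\large Denominators divisible by $\lcm(1,\ldots,n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $a\ne1$ be a positive algebraic number, and let $r$ be the rank of the
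group generated by the ratios of its conjugates. The best known bound for
the irrationality exponent of $\log a$ is $r+2$. We sharpen the underlying
inequality to
\[
 |\log a-P/Q|\ge c\,D^{r+1}Q^{-r-2-\varepsilon},
\]
valid whenever $Q$ is divisible by $D=U\lcm(1,\ldots,n)$. Here $n$ is
arbitrary, the prime factors of $U$ lie in a fixed finite set, and $c>0$
does not depend on $D$. The exponent of $D$ is best possible. It follows
that $\|\lcm(1,\ldots,n)\log a\|^{1/n}\to1$, whatever the degree of $a$.
The same limit holds for $\pi$, for real algebraic irrationals, and for
every real irrational linear form in $1$ and logarithms of algebraic
numbers with algebraic coefficients. These are inequalities of Ridout type
with an unbounded set of primes. We do not lower the exponent $r+2$ for
unrestricted denominators.
\end{abstract}

\paragraph{Contribution and source attribution.}
We use the separated-weight determinant method of OpenAI \cite{OAI}, as
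developed for logarithms by Chudnovsky \cite{C1}. The rank $r$ and the
case $D=1$ of the inequality above are due to Chudnovsky \cite{C2}. Our
contribution is the factor $\lcm(1,\ldots,n)$. Section~\ref{sec:lit}
identifies the borrowed steps.

\section{Results and organization}\label{sec:results}

Write $\|x\|$ for the distance from $x$ to $\Z$, and $L_x$ for the least
common multiple of the positive integers up to $x$. Fix a finite, possibly
empty, set $S$ of primes, and put
\[
 \mathcal M_S=\{UL_n:\ n\ge1,\ U\ge1,\
 \text{every prime factor of $U$ lies in }S\}.
\]
Our theorems say that multiplying a logarithmic number by
$D\in\mathcal M_S$ changes its approximation measure by no more than a
factor $D^{\varepsilon}$. In the table, $q$ is any positive integer. The
implied constants depend on the target, $S$ and $\varepsilon$, and they are
ineffective.

\begin{center}
\renewcommand{\arraystretch}{1.25}
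\begin{tabular}{@{}>{\raggedright\arraybackslash}p{0.38\textwidth}
>{\raggedright\arraybackslash}p{0.40\textwidth}l@{}}
\toprule
\textbf{Target} & \textbf{Lower bound} & \textbf{Statement}\\
\midrule
$\log a$, with $a\ne1$ positive algebraic
& $\|qD\log a\|\gg q^{-r-1}(qD)^{-\varepsilon}$
& Theorem~\ref{thm:log}\\
$\vartheta=\pi$, or the arctangent of a nonzero rational
& $\|qD\vartheta\|\gg q^{-1}(qD)^{-\varepsilon}$
& Theorem~\ref{thm:periods}\\
A real irrational $\vartheta$ in the $\overline\Q$-span of $1$ and the
logarithms of algebraic numbers
& $\|qD\vartheta\|\gg q^{-N}(qD)^{-\varepsilon}$, with $N=N(\vartheta)$
& Theorem~\ref{thm:periods}\\
Multiplicatively independent positive rationals $a_1,\ldots,a_N$
& $\|D\sum b_i\log a_i\|\gg B^{-N}(BD)^{-\varepsilon}$ for integers $b_i$
with $B=\max|b_i|>0$
& Theorem~\ref{thm:tuples}\\
\bottomrule
\end{tabular}
\end{center}

For example, let $\varphi=(1+\sqrt5)/2$. The lower bound for
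$\|L_n\log\varphi\|$ that follows from \cite{C1} is $e^{-(3+\varepsilon)n}$,
and the one from \cite{C2} is $e^{-(2+\varepsilon)n}$. For $\log2$, $\pi$
and $\sqrt2$, exponent two gives $e^{-(1+\varepsilon)n}$. In all four cases
we obtain $e^{-\varepsilon n}$.

Sections~\ref{sec:conv} and~\ref{sec:statements} contain the definitions
and statements. We prove an interpolation theorem in
Section~\ref{sec:interp}, estimate the resulting determinant in
Sections~\ref{sec:arith} and~\ref{sec:analytic}, and compare the estimates
in Section~\ref{sec:param}. Section~\ref{sec:matching} supplies the
algebraic data for each target. Section~\ref{sec:open} records what is not
proved.

\section{Introduction and relation to earlier work}\label{sec:lit}

\subsection{Exponents of logarithms}

Let $\mu$ denote the irrationality exponent. OpenAI \cite{OAI} proved
$\mu(\pi)=2$ by combining interpolation determinants, introduced by Laurent
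\cite{Laurent}, with approximations at widely separated scales, as in
Roth's theorem \cite{Roth}. Liu, Jiang and Zhang \cite{LJZ} obtained
$\mu(\log a)=2$ for positive rational $a\ne1$. For algebraic $a$ of degree
$d$, Theorem~4.1 of \cite{C1} gives $\mu(\log a)\le2d$. This was improved
in \cite{C2} to $r+2\le d+1$. Linear forms in several logarithms are
treated in \cite{C3} for rational arguments and in \cite{CC} for algebraic
ones. These bounds depend only on the size of the denominator.

\subsection{Denominators with prescribed factors}

For an algebraic target, Ridout \cite{Ridout} showed that the part of the
denominator composed of a fixed finite set of primes enters with exponent
one instead of two. Yu \cite{Yu} has recently given a Ridout theorem for
$\pi$. Our factor $U$ is of this classical kind, and we claim no novelty
for it alone. A fixed set $S$ accounts for a divisor of $L_n$ of size at
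most $n^{|S|}$, so such theorems gain nothing from divisibility by $L_n$.
We know of no earlier proof that $\|L_n\vartheta\|^{1/n}\to1$, even for
$\vartheta=\sqrt2$.

\subsection{What is borrowed and what is added}

Section~\ref{sec:interp} follows the geometric argument of \cite{OAI} and
\cite[Section~5]{C1}. Several torus coordinates appear in \cite{C1,C3},
and the residue argument for irrational slopes is that of
\cite[Lemma~12.4]{C1}. The truncation of the logarithm and the count of
repeated Taylor indices come from \cite{OAI} and
\cite[Lemmas~6.1 and~7.1]{C1}. The lattice generated by the pairs
$(1,a')$, with $a'$ conjugate to $a$, is taken from \cite{C2}. There it
indexes the centers, whereas here it indexes the monomials.

The new step concerns the jets in the logarithmic direction. In
\cite{C1,C2} they are made so short that the denominators of $\log(1+t)$
are negligible. We keep them long in one direction, so that these
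denominators make up essentially all of $L_n$. They cost nothing when the
approximation already has $L_n$ in its denominator. In return, the
functions are entire in $z=\log(1+t)$, and Cauchy's inequality on a large
disc gives a saving of the same order as the main terms. Weighing the
denominators of a power series against the radius of a uniformization is a
familiar idea from algebraicity criteria \cite{CC85,Bost}.

\section{Conventions and elementary transfers}\label{sec:conv}

For vectors we write $y^h=\prod_ly_l^{h_l}$ and $|h|=\sum_l|h_l|$. Products
and exponentials of vectors are taken coordinatewise, and $[z^s]F$ is the
coefficient of $z^s$ in $F$. We use the prime number theorem
$\log L_x\sim x$ and Chebyshev's bound $\log L_x\le2x$.

Fix positive weights $V_1,\ldots,V_f$, and let $H\to\infty$. By comparison
with integrals over a simplex,
\begin{equation}\label{eq:simplex}
 \#\{\gamma\in\Z_{\ge0}^f:V\cdot\gamma<H\}\sim\frac{H^f}{f!\,V_1\cdots V_f},
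\end{equation}
and the mean of each $V_b\gamma_b$ over this set is asymptotic to
$H/(f+1)$. The same holds with the cutoff $V\cdot\gamma\le H$.

We need one case of the transference theorem in
\cite[Chapter~V, Theorem~II]{Cassels}.

\begin{lemma}[Transference]\label{lem:transfer}
Let $y\in\R^N$ and $0<\delta<1$. Suppose that $\|b\cdot y\|\le\delta$ for
some nonzero $b\in\Z^N$, and put $B=\max|b_i|$. Then there is an integer
$q$ with
\[
 1\le q\le NB\delta^{-(N-1)/N},\qquad \max_i\|qy_i\|\le N\delta^{1/N}.
\]
\end{lemma}

The next definition extends the matching condition of
\cite[Theorem~10.1]{C1} to tuples. If $\xi$ is a polynomial over a number
field $E$ and $\tau:E\to\C$ is an embedding, then $\xi^\tau$ is obtained by
applying $\tau$ to the coefficients.

\begin{definition}\label{def:matched}
A point $x\in\R^N$, $N\ge1$, is \emph{matched} if there are a number field
$E$, integers $k\ge1$ and $g\ge0$ with $k+g=N+1$, a homomorphism
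$j\mapsto\alpha^j$ from $\Z^g$ to $(E^\times)^k$, and polynomials
\[
 \xi_1=1,\ \xi_2,\ldots,\xi_k,\ \psi_1,\ldots,\psi_g\in E[T_1,\ldots,T_N]
\]
of degree at most one, such that the vectors $\chi_\tau=\xi^\tau(x)$ and
$\lambda_\tau=\psi^\tau(x)$ have the following properties.
\begin{enumerate}
\item[(M1)] For every embedding $\tau$ we have $\chi_\tau\in\Z^k$, and
$e^{j\cdot\lambda_\tau}=\tau(\alpha^j)^{\chi_\tau}$ for all $j\in\Z^g$.
\item[(M2)] The vectors $\chi_\tau$ span $\Q^k$.
\item[(M3)] No nonzero $j\in\Z^g$ satisfies $j\cdot\lambda_\tau=0$ for all
$\tau$.
\end{enumerate}
\end{definition}

For instance, $(\log a_1,\ldots,\log a_N)$ is matched when the $a_i$ are
multiplicatively independent positive rationals. Take $E=\Q$, $k=1$,
$\psi_i=T_i$ and $\alpha^j=\prod a_i^{j_i}$.

\begin{lemma}[Nearby rational points]\label{lem:near}
Let $x$ be matched. If $\rho\in\Q^N$ is close enough to $x$, then
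$\xi_1(\rho),\ldots,\xi_k(\rho)$ are linearly independent over $\Q$, and
the map $j\mapsto(\alpha^j,j\cdot\psi(\rho))$ is injective on $\Z^g$.
\end{lemma}

\begin{proof}
As $\rho\to x$, the vector $\tau(\xi(\rho))=\xi^\tau(\rho)$ tends to
$\chi_\tau$. By (M2), the matrix with rows $\tau(\xi(\rho))$ eventually has
rank $k$. A rational relation among the $\xi_l(\rho)$ would lie in its
kernel, so there is none.

Let $j_1,\ldots,j_t$ be a basis of the kernel of $j\mapsto\alpha^j$. By
(M1), the matrix $(j_i\cdot\lambda_\tau)_{\tau,i}$ has entries in
$2\pi\ii\Z$. Its columns are independent over $\Q$ by (M3), and therefore
over $\C$. The nearby matrix $(\tau(j_i\cdot\psi(\rho)))_{\tau,i}$ also has
rank $t$. Hence $j\mapsto j\cdot\psi(\rho)$ is injective on that kernel.
\end{proof}

\section{Statements and proof strategy}\label{sec:statements}

\begin{theorem}\label{thm:log}
Let $a\ne1$ be a positive algebraic number. Let $r$ be the rank of the
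multiplicative group generated by the ratios of its conjugates. For every
$\varepsilon>0$ there is $c=c(a,S,\varepsilon)>0$ such that
\[
 \|qD\log a\|\ge c\,q^{-r-1}(qD)^{-\varepsilon}
 \qquad(q\ge1,\ D\in\mathcal M_S).
\]
Equivalently, $|\log a-P/Q|\ge cD^{r+1}Q^{-r-2-\varepsilon}$ for all
integers $P$ and $Q\ge1$ and every divisor $D\in\mathcal M_S$ of $Q$.
\end{theorem}

Taking $Q=D$ shows that the exponent of $D$ cannot be increased. The
conjectured lower bound $cQ^{-2-\varepsilon}$ follows whenever
$D\ge Q^{r/(r+1)}$. If some power of $a$ is rational, then $r=0$, and the
exponent of $q$ is also optimal by Dirichlet's theorem.

\begin{theorem}\label{thm:periods}
Let $\vartheta=\beta_0+\beta_1\ell_1+\cdots+\beta_t\ell_t$ be real and
irrational, where $t\ge0$ and all $\beta_i$ and $e^{\ell_i}$ are algebraic.
There is an integer $N=N(\vartheta)$ such that, for every $\varepsilon>0$
and some $c=c(\vartheta,S,\varepsilon)>0$,
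\[
 \|qD\vartheta\|\ge c\,q^{-N}(qD)^{-\varepsilon}
 \qquad(q\ge1,\ D\in\mathcal M_S).
\]
One can take $N=d-1$ if $\vartheta$ is algebraic of degree $d$. One can
take $N=1$ for $\pi$, for $\log\varphi/\sqrt5$, and for the arctangent of a
nonzero rational number.
\end{theorem}

\begin{corollary}\label{cor:harmonic}
For every such $\vartheta$ we have $\|L_n\vartheta\|^{1/n}\to1$, and the
same holds with $\prod_{p\le n}p$ in place of $L_n$. Moreover
\[
 \min_{c_1,\ldots,c_n\in\Z}
 \Bigl|\vartheta-\frac{c_1}1-\frac{c_2}2-\cdots-\frac{c_n}n\Bigr|
 =e^{-(1+o(1))n}.
\]
\end{corollary}

\begin{proof}
Take $q=1$ and $D=L_n$. For the product of the primes, use
$\|hy\|\le h\|y\|$ with the integer $h=L_n/\prod_{p\le n}p=e^{o(n)}$. The
sums $\sum c_i/i$ run through exactly $L_n^{-1}\Z$, so the minimum equals
$\|L_n\vartheta\|/L_n$.
\end{proof}

Both theorems follow from a statement about matched points. By Dirichlet's
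theorem, its exponents $1/N$ and $N$ are optimal for each fixed $D$.

\begin{theorem}\label{thm:tuples}
Let $x\in\R^N$ be matched, and let $\varepsilon>0$. There is $c>0$ such
that, for all $D\in\mathcal M_S$, all integers $q\ge1$, and all nonzero
$b\in\Z^N$ with $B=\max|b_i|$,
\begin{align}
 \max_i\|qDx_i\|&\ge c\,q^{-1/N}(qD)^{-\varepsilon},\label{eq:simult}\\
 \|D\,b\cdot x\|&\ge c\,B^{-N}(BD)^{-\varepsilon}.\label{eq:linear}
\end{align}
\end{theorem}

For logarithms of rationals and $D=1$, inequality \eqref{eq:linear} is the
main theorem of \cite{C3}. The determinant argument proves the following
form of \eqref{eq:simult}.

\begin{proposition}\label{prop:core}
Let $x\in\R^N$ be matched. Let $\eta,\zeta_0$ be positive rationals, let
$\nu>0$, and let $\zeta_p\ge0$ for $p\in S$. Put
$\zeta_S=\sum_{p\in S}\zeta_p$. Suppose that there are arbitrarily large
integers $Q=qUL_n$, with $q,U,n$ positive integers, and points
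$\rho\in Q^{-1}\Z^N$ such that, with $w=\lceil\log Q\rceil$,
\begin{equation}\label{eq:approx}
 |x-\rho|\le e^{-\nu w},\qquad
 \zeta_0w\le\max(n,\eta w),\qquad
 \zeta_pw\le\ord_p(U)\log p\quad(p\in S).
\end{equation}
Then
\begin{equation}\label{eq:core}
 N\nu+\zeta_0+\zeta_S\le(N+1)(1+3\eta).
\end{equation}
\end{proposition}

We build a nonzero determinant from $m$ of the approximations. Clearing
its denominators produces the right side of \eqref{eq:core}. The term
$N\nu$ comes from the approximation errors, and $\zeta_S$ from divisibility
at the primes of $S$. The term $\zeta_0$ is the saving from the long jets.

\section{Weighted interpolation with unequal jet lengths}\label{sec:interp}

Let $k,m\ge1$ and $f=k+m$. Give the coordinates
$Y_1,\ldots,Y_k,X_1,\ldots,X_m$ of $\C^f$ the degree weights $W$, and give
local variables $z_1,\ldots,z_k,u_1,\ldots,u_m$ the weights $V$, where
\[
 W=(w_0,\ldots,w_0,w_1,\ldots,w_m),\qquad
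 V=(v_1,\ldots,v_k,w_1/\theta,\ldots,w_m/\theta).
\]
The $V$-order of a power series is the least weight of its monomials.

\begin{theorem}\label{thm:interp}
Let $J,w_0,\ldots,w_m$ be positive integers and let
$\theta,v_1,\ldots,v_k$ be positive rationals. Assume that
\begin{gather}
 (1+1/f)\theta\le1,\qquad 8J\theta^mw_0^k<v_1\cdots v_k,\qquad
 w_0>kf^2\max_lv_l,\label{eq:volume}\\
 w_i>f!\,f^{2f}\prod_{l=1}^k\max(1,v_l)\prod_{1\le i'<i}\frac{w_{i'}}\theta
 \qquad(1\le i\le m).\label{eq:sep}
\end{gather}
Let $\xi^{(1)},\ldots,\xi^{(m)}\in\C^k$ be vectors, each of which has
$\Q$-linearly independent coordinates. Let
$(y_j,c_j)\in(\C^\times)^k\times\C^m$ be $J$ centers such that, for each
$i$, the $J$ pairs $(y_j,c_{ji})$ are distinct. Then, for arbitrarily large
$H$, the map
\[
 F\longmapsto
 \Bigl(F\bigl(y_je^z,\,(c_{ji}+\xi^{(i)}\cdot z+u_i)_i\bigr)\Bigr)_j
\]
sends the polynomials of $W$-degree at most $H$ onto the direct sum of $J$
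copies of $\C[[z,u]]$ modulo series of $V$-order at least $H$.
\end{theorem}

The substitution in the theorem makes $(z,u)$ a system of local coordinates
at each center. On $\Omega=(\C^\times)^k\times\C^m$ consider the commuting
frame
\[
 \mathcal D_l=Y_l\partial_{Y_l}+\sum_i\xi^{(i)}_l\partial_{X_i}
 \quad(1\le l\le k),\qquad
 \mathcal D_{k+i}=\partial_{X_i}\quad(1\le i\le m).
\]
These fields do not raise $W$-degree. At every center they equal
$\partial_{z_l}$ and $\partial_{u_i}$, so $\mathcal D^\gamma$ lowers
$V$-order by at most $V\cdot\gamma$.

\subsection{The multiplicity estimate}

Let $Z\subset\Omega$ be an irreducible subvariety. A set of indices is a
\emph{coordinate basis} for $Z$ if the corresponding coordinate vector
fields form a basis of the normal space at a general point of $Z$. A
\emph{frame basis} is defined in the same way with the fields
$\mathcal D_b$. The following is \cite[Lemma~5.4]{C1}; we recall the
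argument.

\begin{lemma}\label{lem:mult}
Let $Z$ be a component, of codimension $d\ge1$, of the common zero set in
$\Omega$ of some polynomials $F$ of $W$-degree at most $H$. Let $\sigma>0$,
and suppose that every $\mathcal D^\gamma F$ with $V\cdot\gamma<\sigma H$
vanishes on $Z$. Then every coordinate basis $I$ and every frame basis $I'$
satisfy
\[
 \prod_{a\in I}W_a\le d!\,\sigma^{-d}\prod_{b\in I'}V_b.
\]
\end{lemma}

\begin{proof}
Work near a general point $P$ of $Z$. Flowing from $Z$ along the fields
$\mathcal D_b$, $b\in I'$, defines time functions $\phi_b$ that cut out
$Z$. By Taylor's formula, each $F$ lies in the ideal generated by the
monomials in the $\phi_b$ of weight at least $\sigma H$. Restrict to the
$d$-plane through $P$ on which only the coordinates $x_a$, $a\in I$, vary.
On this plane the $\phi_b$ are local coordinates, and $P$ is an isolated
common zero. Its length is at least the number of monomials of weight below
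$\sigma H$, hence at least $(\sigma H)^d/(d!\prod_{I'}V_b)$.

Replace the equations by $d$ general linear combinations. The zero stays
isolated and its length does not decrease. Substitute
$x_a=x_a(P)-1+y_a^{W_a}$. Then $P$ has $\prod_IW_a$ unramified preimages,
and the equations have ordinary degree at most $H$. B\'ezout's inequality
for isolated zeros \cite[Section~12.3]{Fulton} bounds the length by
$H^d/\prod_IW_a$. Comparing the two bounds proves the lemma.
\end{proof}

\subsection{The inequality for curves}

Let $C\subset\C^f$ be an irreducible curve, and write $x_1,\ldots,x_f$ for
the ambient coordinates. Summing over the points of the smooth complete
model of $C$, put
\[
 \deg_WC=\sum_P\max\Bigl(0,\max_a\frac{-\ord_Px_a}{W_a}\Bigr).
\]
For a point $P$ above a center, let $h_P$ be the least of the numbers
$\ord_P(z_l)/v_l$ and $\theta\ord_P(u_i)/w_i$. Let $h(C)$ be the sum of all
these $h_P$.

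\begin{proposition}\label{prop:curve}
Under the hypotheses of Theorem~\ref{thm:interp}, every irreducible curve
satisfies $\deg_WC\ge(1+1/f)h(C)$.
\end{proposition}

\begin{proof}
Assume that $C$ violates the inequality. In particular $C$ meets a center.

\emph{A persistent component.}
Since $(1+2/f)^f<8$, the count \eqref{eq:simplex} and the second condition
in \eqref{eq:volume} give, for large $H$, a polynomial $F\ne0$ of
$W$-degree at most $H$ and of $V$-order at least $(1+2/f)H$ at every
center. Let $V\cdot\gamma\le H/f$. If $\mathcal D^\gamma F$ were nonzero on
$C$, it would have at least $(1+1/f)Hh(C)$ zeros and at most $H\deg_WC$
poles. So all these derivatives vanish on $C$.

For $0\le n\le f$, consider the common zeros in $\Omega$ of the
$\mathcal D^\gamma F$ with $V\cdot\gamma\le nH/f^2$. Starting from $n=f$,
choose components $Z_n$ of these sets with
\[
 C\cap\Omega\subset Z_f\subset\cdots\subset Z_0\ne\Omega.
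\]
Their dimensions lie between $1$ and $f-1$, so two consecutive ones are
equal to the same variety $Z$. Lemma~\ref{lem:mult} applies to $Z$ with
$\sigma=f^{-2}$. Let $d$ be the codimension of $Z$.

\emph{A differential relation.}
Suppose that every $\partial_{X_i}$ is tangent to $Z$. Then a coordinate
basis consists of $d\le k$ torus indices, and it is also a frame basis. The
lemma gives $w_0^d\le d!\,f^{2d}(\max v_l)^d$, contrary to
\eqref{eq:volume}.

Hence there is a largest $i$ for which $\partial_{X_i}$ is not tangent to
$Z$. Some coordinate basis $I$ contains $k+i$, and then
$\prod_IW_a\ge w_i$. No frame basis contains an index above $k+i$. By
\eqref{eq:sep} and the lemma, every frame basis must therefore contain
$k+i$. The other fields of the frame span the kernel of
\[
 \varpi=dX_i-\sum_l\xi^{(i)}_l\,dY_l/Y_l .
\]
This hyperplane does not map onto the normal space, so it contains the
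tangent space of $Z$ at a general point.

\emph{Residues.}
The form $\varpi$ thus vanishes on any irreducible curve in $Z$ through a
general point. At each point $P$ of the complete model of such a curve, its
residue is $-\sum_l\xi^{(i)}_l\ord_PY_l$. The coordinates of $\xi^{(i)}$
are independent over $\Q$, so all the orders $\ord_PY_l$ are zero. Hence
$Y$ is constant on the curve, and then so is $X_i$. Any two points of $Z$
lie on an irreducible curve in $Z$. Therefore $Y$ and $X_i$ are constant on
$Z$, and so on $C$.

It follows that $C$ meets only one center $(y_j,c_j)$. Some $X_{i'}$ is
nonconstant on $C$, and on $C$ we have $u_{i'}=X_{i'}-c_{ji'}$. This
function has at least $w_{i'}h(C)/\theta$ zeros and at most
$w_{i'}\deg_WC$ poles. So $\deg_WC\ge h(C)/\theta\ge(1+1/f)h(C)$, a
contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:interp}}

Choose a positive integer $R$ such that all $R/W_a$ and $R/V_a$ are
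integers. Embed $\C^f$ in projective space by the monomials of $W$-degree
at most $R$, and let $\overline X$ be the closure. The bundle
$\mathcal O(1)$ has degree $R\deg_WC$ on the closure of a curve
$C\subset\C^f$. Let $\mathcal I$ be the ideal sheaf that is trivial away
from the centers and whose completion at each center is generated by the
$z_l^{R/v_l}$ and the $u_i^{R\theta/w_i}$. Its order along a branch $P$ is
$Rh_P$.

Blow up $\mathcal I$. Let $\mathcal E$ be the exceptional divisor and
$\mathcal H$ the pullback of $\mathcal O(1)$. The class
$\mathcal H-(1+1/f)\mathcal E$ is nef. Indeed, Proposition~\ref{prop:curve}
covers the strict transforms of affine curves, curves at infinity miss
$\mathcal E$, and $-\mathcal E$ is positive on contracted curves. The class
$\mathcal H-\sigma\mathcal E$ is ample for small rational $\sigma>0$. Since
$\mathcal H-\mathcal E$ lies strictly between these two classes, it is
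ample \cite[Corollary~1.4.10]{Laz}.

Serre vanishing and \cite[Lemma~5.4.24]{Laz} now give
$H^1(\overline X,\mathcal I^n(n))=0$ for large $n$. So the sections of
$\mathcal O(n)$ surject onto $\mathcal O/\mathcal I^n$. For large $n$ these
sections come from forms of degree $n$ on the projective space, hence from
polynomials of $W$-degree at most $nR$. Every element of $\mathcal I^n$ has
$V$-order at least $nR$ at each center. This proves the theorem with
$H=nR$. \qed

\section{The determinant and its arithmetic lower bound}\label{sec:arith}

Assume the hypotheses of Proposition~\ref{prop:core}, with the notation of
Definition~\ref{def:matched}. Let $b$ be a common denominator for the
coefficients of $\xi$ and $\psi$ and for the coordinates of the $\alpha^j$,
where $j$ runs through the standard basis of $\Z^g$. Fix a real $\kappa>1$,
a rational $\theta$, and reals $A,A'$ with
\begin{equation}\label{eq:params}
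 0<\theta<\kappa^{-N-1},\qquad 0<A<\theta\kappa^N,\qquad
 0<A'<\theta\kappa.
\end{equation}
For a large integer $m$ put
\[
 K=\lceil\kappa^m\rceil,\qquad J=K^g,\qquad w_0=mK,\qquad
 v_1=\frac1{\theta\zeta_0},\qquad v_2=\cdots=v_k=\frac1{\theta\eta}.
\]
The weights $v_l$ do not depend on $m$. Since
$J\theta^mw_0^k=m^kK^{N+1}\theta^m\to0$, the conditions \eqref{eq:volume}
hold for large $m$. We may also assume $\log b\le\eta w_0$.

Next choose solutions $\rho_1,\ldots,\rho_m$ of \eqref{eq:approx}, one
after another, with denominators $Q_i=q_iU_iL_{n_i}$ and weights
$w_i=\lceil\log Q_i\rceil$. Take them so large that $w_i\ge w_0$, that
\eqref{eq:sep} holds, and that Lemma~\ref{lem:near} applies. Put
\[
 \xi^{(i)}=\xi(\rho_i)\in E^k,\qquad \psi^{(i)}=\psi(\rho_i)\in E^g.
\]

We form a matrix whose columns are the pairs $(h,\gamma)$ and whose rows
are the triples $(j,s,\beta)$ with $h,s\in\Z_{\ge0}^k$,
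$\gamma,\beta\in\Z_{\ge0}^m$, and
\[
 w_0|h|+w\cdot\gamma\le H,\qquad j\in\{0,\ldots,K-1\}^g,\qquad
 v\cdot s+w\cdot\beta/\theta<H.
\]
Here $w=(w_1,\ldots,w_m)$. The entry is
\begin{equation}\label{eq:entry}
 [z^su^\beta]\ (\alpha^je^z)^h
 \prod_{i=1}^m\bigl(j\cdot\psi^{(i)}+\xi^{(i)}\cdot z+u_i\bigr)^{\gamma_i}
 \ \in E.
\end{equation}
Embed $E$ in $\C$. By Lemma~\ref{lem:near}, Theorem~\ref{thm:interp}
applies to the centers $(\alpha^j,(j\cdot\psi^{(i)})_i)$. So for
arbitrarily large $H$ there is a nonzero minor $\Delta\in E$ that uses all
$M$ rows. From now on, ``columns'' means the columns of this minor.

In this section and the next, $o(1)$ denotes a quantity whose absolute
value has upper limit at most $\epsilon(m)$ as $H\to\infty$, where
$\epsilon(m)\to0$ as $m\to\infty$. The function $\epsilon(m)$ and all
implied constants are independent of the chosen approximations and columns.
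By \eqref{eq:simplex} and the formula for the means,
\begin{equation}\label{eq:means}
 M\sim\frac{K^g\theta^mH^f}{f!\prod_lv_l\prod_{i=1}^mw_i},\qquad
 \frac{\sum_{\rm rows}w\cdot\beta}{MH}=\theta+o(1),\qquad
 \frac{\log K\sum_{\rm rows}s_1}{MH}=\theta\zeta_0\log\kappa+o(1).
\end{equation}
Indeed, the last two quantities tend to $\theta m/(f+1)$ and
$\theta\zeta_0\log K/(f+1)$ as $H\to\infty$.

\begin{lemma}\label{lem:lower}
There is an embedding $\tau$ of $E$ for which
\[
 \frac{\log|\tau\Delta|}{MH}\ge
 -(1+3\eta)(1-\theta)+\zeta_S(A'-\theta)+o(1).
\]
\end{lemma}

\begin{proof}
\emph{Truncation.}
Give a new variable $t_l$ the weight $v_l$, and put
\[
 G_{il}(t_l)=\sum_{1\le a\le w_i/(\theta v_l)}\frac{(-1)^{a+1}t_l^a}{a}.
\]
Consider the substitution
\[
 z_l\mapsto\log(1+t_l),\qquad
 u_i\mapsto u_i-\sum_l\xi_l^{(i)}\bigl(\log(1+t_l)-G_{il}(t_l)\bigr).
\]
It sends $z^su^\beta$ to $t^su^\beta$ plus monomials of strictly larger
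weight. So it acts on the coefficients of weight below $H$ by a
unitriangular matrix. Hence $\Delta$ is also the determinant with entries
\begin{equation}\label{eq:trunc}
 [t^su^\beta]\ (\alpha^j)^h(1+t)^h\prod_i
 \Bigl(j\cdot\psi^{(i)}+\sum_l\xi^{(i)}_lG_{il}(t_l)+u_i\Bigr)^{\gamma_i}.
\end{equation}

\emph{Denominators.}
Put $d_i=bQ_iL_{\eta w_i}$, so that $\log d_i\le(1+3\eta)w_i$. For $l\ge2$
the polynomial $G_{il}$ has degree at most $\eta w_i$. Therefore
\[
 \Phi_{ji}=d_i\Bigl(j\cdot\psi^{(i)}
   +\sum_{l\ge2}\xi_l^{(i)}G_{il}(t_l)\Bigr)
 \in\mathcal O_E[t_2,\ldots,t_k].
\]
The long polynomial $G_{i1}$ has degree at most
$\zeta_0w_i\le\max(n_i,\eta w_i)$. Its coefficient $\xi^{(i)}_1$ equals
$1$, so the factor $L_{n_i}$ of $Q_i$ is available to clear its
denominators:
\begin{equation}\label{eq:free}
 d_iG_{i1}\in U_i\,\Z[t_1].
\end{equation}
This is the only use of the divisibility of $Q_i$ by $L_{n_i}$.

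Multiply each column of \eqref{eq:trunc} by $b^{gK|h|}\prod d_i^{\gamma_i}$
and each row by $\prod d_i^{-\beta_i}$. The entries become
\begin{equation}\label{eq:integral}
 [t^su^\beta]\ (b^{gK}\alpha^j)^h(1+t)^h
 \prod_i\bigl(d_iG_{i1}+\Phi_{ji}+u_i\bigr)^{\gamma_i}\ \in\mathcal O_E,
\end{equation}
and the determinant becomes $C_H\Delta$ for a positive number $C_H$. A
nonzero entry has $\gamma\ge\beta$ coordinatewise. Since $\Delta\ne0$, the
exponent $\sum_{\rm col}\gamma_i-\sum_{\rm rows}\beta_i$ of each $d_i$ in
$C_H$ is nonnegative. Using $w\cdot\gamma\le H$, $K|h|\le H/m$ and
\eqref{eq:means}, we get
\begin{equation}\label{eq:cost}
 \frac{\log C_H}{MH}\le(1+3\eta)(1-\theta)+o(1).
\end{equation}

\emph{The primes of $S$.}
Write $s',t',h'$ for the vectors $s,t,h$ with the first coordinate removed.
By Taylor's formula in $u$, the entry \eqref{eq:integral} is the sum over
$\delta\ge\beta$ of the product of the two numbers
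\[
 \binom\delta\beta[t_1^{s_1}](1+t_1)^{h_1}
 \prod_i(d_iG_{i1})^{\delta_i-\beta_i},
 \qquad
 [t'^{\,s'}u^\delta]\,(b^{gK}\alpha^j)^h(1+t')^{h'}
 \prod_i(\Phi_{ji}+u_i)^{\gamma_i}.
\]
So the matrix factors as $\mathcal B\mathcal C$, with intermediate index
$(j,s',h_1,\delta)$, where $w\cdot\delta\le H$. An entry of $\mathcal B$ is
zero unless $(j,s')$ agrees with the row and $\delta\ge\beta$. An entry of
$\mathcal C$ is zero unless $h_1$ agrees with the column. The matrix
$\mathcal C$ has entries in $\mathcal O_E$. By \eqref{eq:free} and
\eqref{eq:approx}, each entry $y$ of $\mathcal B$ is a rational integer
with $\ord_p(y)\log p\ge\zeta_p\,w\cdot(\delta-\beta)$ for $p\in S$.

Let $M'$ be the number of intermediate indices with $w\cdot\delta<A'H$. We
have $s_l<H/v_l$, $h_1\le H/w_0$ and $w_0\ge\kappa^m$, so
\[
 \limsup_{H\to\infty}\frac{M'}M
 \le\frac{f!}{m!}\,\frac{v_1}{w_0}\Bigl(\frac{A'}\theta\Bigr)^m
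 \le f^kv_1\Bigl(\frac{A'}{\theta\kappa}\Bigr)^m.
\]
Thus $M'/M=o(1)$ by \eqref{eq:params}. Any $M$ distinct intermediate
indices have $\sum w\cdot\delta\ge(M-M')A'H$. The greatest common divisor
$C_H'$ of the $M\times M$ minors of $\mathcal B$ therefore satisfies
\begin{equation}\label{eq:padic}
 \frac{\log C_H'}{MH}\ge\zeta_S(A'-\theta)+o(1).
\end{equation}
By the Cauchy--Binet formula, $C_H\Delta/C'_H$ is a nonzero algebraic
integer. One of its conjugates has modulus at least one. Now
\eqref{eq:cost} and \eqref{eq:padic} give the lemma.
\end{proof}

\section{Analytic translation and the saving from long jets}
\label{sec:analytic}

For the upper bound we return to the entries \eqref{eq:entry}, which are
Taylor coefficients of entire functions.

\begin{lemma}\label{lem:upper}
Every embedding $\tau$ of $E$ satisfies
\[
 \frac{\log|\tau\Delta|}{MH}\le
 -\nu(A-\theta)-\theta\zeta_0\log\kappa+o(1).
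\]
\end{lemma}

\begin{proof}
Fix $\tau$, and write $\chi=\chi_\tau$, $\lambda=\lambda_\tau$ and
$y_j=\tau(\alpha^j)$.

\emph{Translation.}
Since $\chi_1=1$, the vector $h^*=h-h_1\chi$ lies in
$\{0\}\times\Z^{k-1}$. For a given $j$ put
\[
 \Lambda=j\cdot\lambda+\chi\cdot z,\qquad
 \epsilon_i=j\cdot\bigl(\psi^\tau(\rho_i)-\psi^\tau(x)\bigr)
   +\bigl(\xi^\tau(\rho_i)-\xi^\tau(x)\bigr)\cdot z.
\]
By (M1), the image of \eqref{eq:entry} under $\tau$ is
\[
 [z^su^\beta]\ (y_je^z)^{h^*}\,e^{h_1\Lambda}
 \prod_i(\Lambda+\epsilon_i+u_i)^{\gamma_i}.
\]
There is a constant $c\ge1$, depending only on the data of
Definition~\ref{def:matched}, such that $|h^*|\le cH/w_0$ and such that, on
the polydisc $\max_l|z_l|\le K$,
\begin{equation}\label{eq:sizes}
 |\Lambda|\le cK,\qquad |\epsilon_i|\le cKe^{-\nu w_i},\qquad
 |(y_je^z)^{h^*}|\le e^{cK|h^*|}.
\end{equation}
Put $R=e^2cK$. For each column, expand in independent variables $T,X$:
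\[
 e^{h_1T}\prod_i(T+X_i)^{\gamma_i}
 =\sum_{a\ge0}\ \sum_{w\cdot\delta\le H}F_{a,\delta}\,(T/R)^aX^\delta.
\]
Since $w_i\ge w_0=mK$, the numbers $h_1$, $|\gamma|$ and $|\delta|$ are at
most $H/(mK)$. Cauchy's inequality on $|T|=R$, $|X_i|=1$ gives
$|F_{a,\delta}|\le e^{h_1R}(R+1)^{|\gamma|}\le e^{O(H/m)}$.

Substitute $T=\Lambda$ and $X_i=\epsilon_i+u_i$. The matrix of $\tau\Delta$
then factors as $\mathcal B\mathcal C$, with intermediate indices
\[
 (a,\delta,h^*),\qquad a\ge0,\quad w\cdot\delta\le H,\quad
 h^*\in\{0\}\times\Z^{k-1},\quad |h^*|\le cH/w_0.
\]
The entry of $\mathcal C$ in column $(h,\gamma)$ is $F_{a,\delta}$ if
$h^*=h-h_1\chi$, and zero otherwise. The entry of $\mathcal B$ in row
$(j,s,\beta)$ is zero unless $\delta\ge\beta$, and in that case it equals
\[
 \binom\delta\beta\,[z^s]\ (\Lambda/R)^a\,\epsilon^{\delta-\beta}\,
 (y_je^z)^{h^*}.
\]
Apply Cauchy's inequality on the polydisc of radius $K$. By
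\eqref{eq:sizes} and $\binom\delta\beta\le2^{|\delta|}$, this entry has
modulus at most
\begin{equation}\label{eq:Bentry}
 K^{-s_1}\exp\bigl(-2a-\nu\,w\cdot(\delta-\beta)+O(H/m)\bigr).
\end{equation}
The factor $K^{-s_1}$ is the new saving. The mean of $s_1$ has order only
$H/m$, but $\log K$ has order $m$.

\emph{Collisions.}
Let $M''$ be the number of intermediate indices with
$a+\nu\,w\cdot\delta<\nu AH$. Such an index has $a<\nu AH$ and
$w\cdot\delta<AH$. Since $K^gw_0^{k-1}\ge\kappa^{Nm}$,
\[
 \limsup_{H\to\infty}\frac{M''}M
 \le\nu A\Bigl(\frac{2c}{w_0}\Bigr)^{k-1}\frac{f!}{m!}\,
   \frac{v_1\cdots v_k}{K^g}\Bigl(\frac A\theta\Bigr)^m
 \ll f^k\Bigl(\frac A{\theta\kappa^N}\Bigr)^m.
\]
Thus $M''/M=o(1)$ by \eqref{eq:params}. Over any set of $M$ distinct
intermediate indices, the sum of $a+\nu\,w\cdot\delta$ is at least
$\nu AH(M-M'')$.

Apply the Cauchy--Binet formula with $a$ restricted to a finite range, and
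then let the range grow. We use one half of the exponent $-2a$ in
\eqref{eq:Bentry} for the preceding bound, and the other half for
convergence. This gives
\[
 |\tau\Delta|\le(M!)^2\Bigl(\sum_{(a,\delta,h^*)}e^{-a}\Bigr)^M
 K^{-\sum_{\rm rows}s_1}
 \exp\Bigl(\nu\sum_{\rm rows}w\cdot\beta-\nu AH(M-M'')+O(MH/m)\Bigr).
\]
Both $M$ and the sum over $(a,\delta,h^*)$ grow polynomially in $H$. So the
logarithm of the first two factors, divided by $MH$, tends to zero. The
lemma now follows from \eqref{eq:means}.
\end{proof}

\section{Parameters and proof of the bounds for tuples}\label{sec:param}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
The choices were made in the order
\[
 (\kappa,\theta,A,A');\qquad m;\qquad \rho_1,\ldots,\rho_m;\qquad H.
\]
Compare Lemmas~\ref{lem:lower} and~\ref{lem:upper}. Let $H\to\infty$ with
everything else fixed, and then let $m\to\infty$. We obtain
\[
 \nu(A-\theta)+\theta\zeta_0\log\kappa+\zeta_S(A'-\theta)
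 \le(1+3\eta)(1-\theta)
\]
for all parameters satisfying \eqref{eq:params}. Divide by $\theta$, let
$A\to\theta\kappa^N$ and $A'\to\theta\kappa$, and then let
$\theta\to\kappa^{-N-1}$. This gives
\[
 \nu(\kappa^N-1)+\zeta_0\log\kappa+\zeta_S(\kappa-1)
 \le(1+3\eta)(\kappa^{N+1}-1)\qquad(\kappa>1).
\]
Dividing by $\kappa-1$ and letting $\kappa\to1$ proves \eqref{eq:core}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tuples}]
Suppose that
\begin{equation}\label{eq:bad}
 \max_i\|Qx_i\|<q^{-1/N}Q^{-\varepsilon}
\end{equation}
along a sequence $Q=qUL_n\to\infty$, with each $U$ composed of primes of
$S$. Pass to a subsequence on which
\[
 \frac{\log L_n}{\log Q}\to\zeta_0^*,\qquad
 \frac{\ord_p(U)\log p}{\log Q}\to\zeta_p^*\quad(p\in S).
\]
Let $\zeta^*$ be the sum of these limits, so that
$\log q/\log Q\to1-\zeta^*$. By the prime number theorem,
$n/\log Q\to\zeta_0^*$ as well.

For a small rational $\eta>0$ put
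\[
 \nu=1+\frac{1-\zeta^*}N+\frac\varepsilon2,\qquad
 \zeta_p=\max(0,\zeta_p^*-\eta).
\]
If $\zeta_0^*\le2\eta$, put $\zeta_0=\eta$. Otherwise choose a rational
$\zeta_0$ with $\zeta_0^*-\eta<\zeta_0<\zeta_0^*$. Then \eqref{eq:approx}
holds far out in the sequence, with $\rho$ a point of $Q^{-1}\Z^N$ nearest
to $x$. But
\[
 N\nu+\zeta_0+\zeta_S\ge N+1+N\varepsilon/2-(|S|+1)\eta,
\]
which contradicts \eqref{eq:core} when $\eta$ is small.

So \eqref{eq:bad} holds for only finitely many pairs $(q,D)$, where $Q=qD$.
Its left side never vanishes, since otherwise every multiple of $q$ would
give a solution. This proves \eqref{eq:simult}.

For \eqref{eq:linear}, let $\delta\in(0,1)$ be any number with
$\|D\,b\cdot x\|\le\delta$. Apply Lemma~\ref{lem:transfer} to $y=Dx$.
Insert the resulting $q$ into \eqref{eq:simult}, used with an exponent
$\varepsilon'<N^{-2}$. We obtain
\[
 N\delta^{1/N}\ge
 c\,\bigl(NB\delta^{-(N-1)/N}\bigr)^{-1/N}(NBD/\delta)^{-\varepsilon'}.
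\]
Hence $\delta^{N^{-2}-\varepsilon'}\gg B^{-1/N}(BD)^{-\varepsilon'}$, with
a constant independent of $b$, $D$ and $\delta$. Taking $\varepsilon'$
small in terms of $\varepsilon$ and $N$ gives \eqref{eq:linear}.
\end{proof}

\section{Matching the field embeddings}\label{sec:matching}

Suppose that an irrational $\vartheta$ lies in
$\Q+\Q x_1+\cdots+\Q x_N$, where $x$ is matched. Write
$h\vartheta=b_0+b\cdot x$ with integers $h\ge1$, $b_0$ and a nonzero
$b\in\Z^N$. Then \eqref{eq:linear} gives
\begin{equation}\label{eq:span}
 \|qD\vartheta\|\ge h^{-1}\|D\,(qb)\cdot x\|\gg q^{-N}(qD)^{-\varepsilon}.
\end{equation}
It remains to place each target in such a span. When $E\subset\C$ is Galois
over $\Q$, we identify its embeddings with the elements of its Galois group
$\mathcal G$.

\subsection{One logarithm}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Replacing $a$ by a positive power changes neither $r$ nor $\Q\log a$. We
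may therefore assume that the conjugates of $a$ generate a torsion-free
group. Let $E$ be the Galois closure of $\Q(a)$, and put $k=r+1$ and $g=1$.
Choose a basis $\alpha_2,\ldots,\alpha_k$ of the group generated by the
ratios of the conjugates, and put $\alpha=(a,\alpha_2,\ldots,\alpha_k)$.

The pairs $(1,\sigma a)$, $\sigma\in\mathcal G$, generate a subgroup of
$\Z\times E^\times$ that is stable under $\mathcal G$. This subgroup has
the basis $(1,a),(0,\alpha_2),\ldots,(0,\alpha_k)$. Let
$\phi(\sigma)\in\Z^k$ be the coordinate vector of $(1,\sigma a)$. Then
\[
 \phi_1(\sigma)=1,\qquad \alpha^{\phi(\sigma)}=\sigma a,
\]
and the vectors $\phi(\sigma)$ span $\Q^k$.

Let $\mathcal F$ be the $E$-span of the functions $\phi_1,\ldots,\phi_k$ on
$\mathcal G$; it has dimension $k$. The group $\mathcal G$ acts on the
subgroup above by integer matrices. So $\mathcal F$ is stable under the
semilinear action
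\[
 (\tau F)(\sigma)=\tau\bigl(F(\tau^{-1}\sigma)\bigr).
\]
By Galois descent, $\mathcal F$ has a basis of invariant functions, and we
may include the constant $1$ in it. An invariant function satisfies
$F(\sigma)=\sigma(F(1))$. Thus the basis consists of functions
$\sigma\mapsto\sigma(\omega_i)$, $0\le i\le r$, with $\omega_0=1$. Every
function in $\mathcal F$ depends only on $\sigma a$. Hence each $\omega_i$
lies in $\Q(a)$, and in particular it is real.

Write $\phi_l(\sigma)=\sum_ib_{li}\,\sigma(\omega_i)$ with $b_{li}\in E$.
Put $\sigma=\tau^{-1}$ and apply $\tau$ to get
\[
 \phi_l(\tau^{-1})=\sum_{i=0}^r\tau(b_{li})\,\omega_i.
\]
Now take
\[
 x=(\omega_1,\ldots,\omega_r,\log a),\qquad
 \xi_l=b_{l0}+\sum_{i=1}^rb_{li}T_i,\qquad \psi_1=T_{r+1},
\]
and let $\alpha^j$ be the $j$th power of $\alpha$. We have $\xi_1=1$,
$\chi_\tau=\phi(\tau^{-1})$ and $\lambda_\tau=\log a\ne0$. Moreover
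$\tau(\alpha)^{\chi_\tau}=\tau(\tau^{-1}a)=a$. So (M1)--(M3) hold, and $x$
is matched with $N=r+1$. The theorem follows from \eqref{eq:span}.
\end{proof}

\subsection{Algebraic coefficients and circular values}

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
\emph{The cases with $N=1$.}
A real number $\vartheta\ne0$ is matched, with $k=g=1$ and $\psi_1=cT_1$,
if there are $c,\alpha\in E^\times$ with
$e^{\tau(c)\vartheta}=\tau(\alpha)$ for every $\tau$. For $\pi$,
$\log\varphi/\sqrt5$ and $\arctan y$, take $(c,\alpha)$ to be,
respectively,
\[
 (\ii,-1),\qquad(2\sqrt5,\varphi^2),\qquad
 \Bigl(2\ii,\frac{1+\ii y}{1-\ii y}\Bigr),
\]
with $E=\Q(c)$.

\emph{The general case.}
If $e^\ell$ is algebraic, then so are $e^{\operatorname{Re}\ell}$ and
$e^{\ii\operatorname{Im}\ell}$. Take real parts in the expression for
$\vartheta$. Then select a $\Q$-basis from the real logarithms that occur,
and another from the purely imaginary ones. After changing $t$, this gives
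a real number field $F$, real numbers $y_1,\ldots,y_t$, and
$c_1,\ldots,c_t\in\{1,\ii\}$ such that
\[
 \vartheta\in F+Fy_1+\cdots+Fy_t,\qquad a_u=e^{c_uy_u}\in F(\ii),
\]
and such that the $c_uy_u$ are linearly independent over $\Q$. If
$\vartheta$ is algebraic, take $t=0$ and $F=\Q(\vartheta)$.

Let $\omega_1=1,\omega_2,\ldots,\omega_d$ be a basis of $F$. Let $x$
consist of $\omega_2,\ldots,\omega_d$ and all the products $\omega_iy_u$.
Its length is $N=d(t+1)-1$, which is positive because $\vartheta$ is
irrational. By \eqref{eq:span}, it suffices to show that $x$ is matched. We
take $k=d$, $g=dt$, and for $E$ the Galois closure of $F(\ii)$.

Let $\sigma_1,\ldots,\sigma_d\in\mathcal G$ restrict to the $d$ embeddings
of $F$. For each $\tau$, exactly one index $l=l(\tau)$ makes $\tau\sigma_l$
the identity on $F$, and every index occurs. Let $(\omega_i^*)$ be the
basis dual to $(\omega_i)$ under the trace, and put
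\[
 \Lambda_l(Z_1,\ldots,Z_d)=\sum_i\sigma_l(\omega_i^*)Z_i.
\]
The matrices $(\sigma_l\omega_i)$ and $(\sigma_l\omega_i^*)$ are inverse
transposes of each other. Hence $\Lambda_l^\tau(\omega_1,\ldots,\omega_d)$
equals $1$ if $l=l(\tau)$, and $0$ otherwise.

Write $T_i$ and $T_{iu}$ for the variables belonging to $\omega_i$ and
$\omega_iy_u$. Define
\[
 \xi_1=1,\qquad \xi_l=\Lambda_l(1,T_2,\ldots,T_d)\quad(l\ge2),\qquad
 \psi_{ul}=\sigma_l(c_u)\,\Lambda_l(T_{1u},\ldots,T_{du}).
\]
In terms of the standard basis $(\mathbf e_l)$ of $\Z^d$, put
$\chi^{(1)}=\mathbf e_1$ and $\chi^{(l)}=\mathbf e_1+\mathbf e_l$ for
$l\ge2$. Then $\chi_\tau=\chi^{(l(\tau))}$. These vectors form a basis of
$\Z^d$, which proves (M2). We can therefore define the image
$\alpha_{ul}\in(E^\times)^d$ of the basis vector $(u,l)$ of $\Z^g$ by
\[
 \alpha_{ul}^{\chi^{(l)}}=\sigma_l(a_u),\qquad
 \alpha_{ul}^{\chi^{(l')}}=1\quad(l'\ne l).
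\]

The coordinate $(u,l)$ of $\lambda_\tau$ is $\tau\sigma_l(c_u)\,y_u$ if
$l=l(\tau)$, and zero otherwise. For $l=l(\tau)$, the automorphism
$\tau\sigma_l$ acts on $F(\ii)$ as the identity or as complex conjugation.
In either case $\exp(\tau\sigma_l(c_u)y_u)=\tau\sigma_l(a_u)$, which proves
(M1). Finally, for $\tau=\sigma_l^{-1}$ we have
$j\cdot\lambda_\tau=\sum_uj_{ul}c_uy_u$. The independence of the $c_uy_u$
now gives (M3).
\end{proof}

\section{What remains open}\label{sec:open}

The conjecture $\mu(\log a)=2$ for every positive algebraic $a\ne1$ is not
proved here. For $D=1$, Theorem~\ref{thm:log} gives the same exponent as
\cite{C2}. In particular, it gives only $\mu(\log\varphi)\le3$.

The exponent $r+1$ of $q$ arises because we regard $q\log a-P$ as a linear
form in $1,\omega_1,\ldots,\omega_r,\log a$. For general forms in these
numbers that exponent is optimal. An improvement would have to use the
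vanishing of the coefficients of $\omega_1,\ldots,\omega_r$, and our
estimates make no use of it.

The multiplier $L_n$ is also tied to the method. It enters through
\eqref{eq:free}, as the common denominator of a truncated logarithmic
series. We do not obtain the corresponding statements for $L_n^2$, for
$n!$, or for an arbitrary divisor of $L_n$.

\end{document}
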